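\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Question}[Theorem]{Question}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\udim}{\operatorname{\underline{dim}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Crystals and the word problem for Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

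\begin{document}

\begin{abstract}
We show that the word problem in every finitely generated Artin group can be solved in polynomial time. A word acts on spherical objects in a 2-Calabi--Yau category. The resulting complexes can be exponentially large, but their cohomology is rigid, and so can be stored and updated as an element of Kashiwara's crystal $B(\infty)$. The algorithm is justified by an induction on the top cohomology of a complex.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context}
Let $(m_{st})$ be a Coxeter matrix on a finite non-empty set $\Gamma$. The Artin group $\Br$ has generators $\sigma_s$ for $s\in\Gamma$, and relations $\sigma_s\sigma_t\cdots=\sigma_t\sigma_s\cdots$, with $m_{st}$ letters on each side, whenever $m_{st}<\infty$. Write $\Br^+$ for the submonoid generated by the $\sigma_s$.

Solving the word problem in $\Br$ is one of the basic questions in the subject \cite{GP,Boyd}. Solutions are known in spherical type \cite{BS,Del}, in FC type \cite{Alt}, in the locally non-spherical case \cite{Che} and in Euclidean type \cite{MS}. Quadratic time is possible in spherical type \cite{Cha}, in large type \cite{HR}, and for diagrams with no $A_3$ or $B_3$ subdiagram \cite{BCHMR}. Each of these arguments depends on the shape of the diagram. A proof of the $K(\pi,1)$ conjecture has recently appeared \cite{OAI}, but asphericity does not by itself provide an algorithm.

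This paper gives a polynomial-time algorithm, with no hypothesis on the diagram.

\subsection{Constructions}
We unfold the Coxeter matrix to a quiver $Q$ with vertex set $I$. The group $\Br$ acts on the 2-Calabi--Yau category $\cD$ of the preprojective algebra of $Q$, each generator acting as a product of spherical twists $T_i$ in simple modules $\cS_i$.

One cannot afford to compute this action directly: already in the three-strand braid group, the cohomology of $(\sigma_1\sigma_2^{-1})^L\cS_i$ has dimension exponential in $L$. However, the total cohomology $H^*(Y)$ of a spherical object $Y$ is a rigid module. It therefore determines an irreducible component of Lusztig's nilpotent variety, that is, an element $b(Y)$ of the crystal $B(\infty)$ of $Q$. We compute with these elements instead.

\subsection{Results}
Our main result is as follows.

\begin{Theorem}[\ref{main text}]\label{main}
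For every Coxeter matrix there are algorithms which, given a word of length $L$ in the $\sigma_s^{\pm1}$, decide
\begin{enumerate}
\item whether it represents the identity of $\Br$, in time $O(L^4)$;
\item whether it represents an element of $\Br^+$, in time $O(L^5)$.
\end{enumerate}
\end{Theorem}

The algorithms only add and compare integers. They rest on a formula for $b(T_i^{\pm1}Y)$ in terms of $b(Y)$ (Proposition~\ref{twist formula}), and on a way of evaluating it with $O(L)$ integers of $O(L)$ bits each (Lemma~\ref{convert}).

We also need to know that the action detects the identity. Write $\bS$ for the sum of the simple modules lying over $\Gamma$.

\begin{Proposition}[\ref{positivity}]\label{positivity intro}
An element $\beta\in\Br$ lies in $\Br^+$ if and only if $\beta^{-1}\bS$ has no cohomology in positive degrees.
\end{Proposition}

In particular the action is faithful. Faithfulness is due to \cite{KhS,ST} in type $A$ and to \cite{BT} in type ADE; see also \cite{Jen}. We have no published reference in the generality required, so we give a full proof. On its own, faithfulness gives no polynomial bound.

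\subsection{Method}
The starting point is the classification of spherical objects by Smith and Wemyss \cite[\S6]{SW}, extended in \cite{HW}. They use a spectral sequence to show that a complex with no negative self-extensions admits no maps from its top cohomology to its bottom cohomology. This lets them shorten the complex by mutation.

We use this idea twice. The middle column of the same spectral sequence gives the rigidity on which the algorithm depends. Proposition~\ref{positivity intro} is proved by mutating away the top cohomology, along a whole path in the Cayley graph at once. In \cite{SW} the required mutation exists because the algebras have finite representation type. Here they are wild, and we induct instead on the nef part in a Zariski decomposition of the top cohomology.

Several ingredients have precedents. Measuring spherical cosets by harmonic heights is an idea of \cite{OAI}, although no result of that paper is used. The unfolding by fusion categories follows \cite{MOV,HL}. The link between reflection functors and Saito's crystal reflections \cite{Sai} is due to \cite{BK}, and in finite type Park \cite{Park} defined a braid action on extended crystals by the formula that appears below. For braid groups, Dynnikov \cite{Dyn} solved the word problem using a piecewise linear action on integer vectors, and our algorithm may be viewed as an analogue of his.

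\subsection*{Conventions}
We work over $\mathbb{C}$. Running times count bit operations, with the Coxeter matrix fixed. We write $W$ for the Coxeter group and $\sigma_w\in\Br^+$ for the positive lift of $w\in W$. A subset $J\subset\Gamma$ is \emph{spherical} if $W_J$ is finite. Vectors are compared coordinatewise.

\section{Preprojective algebras and twists}

\subsection{Unfolding}
Add a vertex $o$ with $m_{os}=\infty$ for all $s\in\Gamma$, and totally order $\widehat\Gamma=\Gamma\sqcup\{o\}$.

For finite $m\geq3$, the fusion category $\cF_m$ of $\mathfrak{sl}_2$ at level $m-2$ has self-dual simple objects $V_0,\dots,V_{m-2}$. They satisfy $V_1\otimes V_j\cong V_{j-1}\oplus V_{j+1}$, where terms out of range are omitted. Let $\cF$ be the Deligne product of the $\cF_m$ over those $m$ which occur in the matrix. It is a spherical fusion category. Write $\Lambda$ for its set of simple objects and $d$ for Frobenius--Perron dimension. Then $d(\lambda)\geq1$ for $\lambda\in\Lambda$, and for any $V\in\cF$
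\begin{equation}\label{regular}
\sum_{\lambda\in\Lambda}d(\lambda)[V\otimes\lambda]=d(V)\sum_{\lambda\in\Lambda}d(\lambda)[\lambda];
\end{equation}
see \cite[\S3.3]{EGNO}. Define $V_{st}$ to be $0$ if $m_{st}=2$, to be $\one\oplus\one$ if $m_{st}=\infty$, and to be $V_1\in\cF_{m_{st}}$ otherwise. In all cases $d(V_{st})=2\cos(\pi/m_{st})$.

The quiver $Q$ has vertex set $I=\widehat\Gamma\times\Lambda$, and $\dim\Hom(V_{st}\otimes\lambda,\mu)$ arrows $(s,\lambda)\to(t,\mu)$ for $s<t$. Let $\Pi$ be its preprojective algebra, and $\cA$ the category of finite-dimensional nilpotent $\Pi$-modules. From now on `module' means an object of $\cA$. Let $\cD$ be the category of complexes of $\Pi$-modules whose total cohomology lies in $\cA$, inside the derived category.

Because of $o$, no component of $Q$ is Dynkin, so the following standard facts apply \cite{BIRS,ST}. The category $\cD$ is 2-Calabi--Yau. Each simple module $\cS_i$ is spherical. For $i\neq j$, the space $\Hom^*(\cS_i,\cS_j)$ lies in degree one, and its dimension is the number of edges joining $i$ and $j$. The twists $T_i$ are autoequivalences, they satisfy the braid relations of $Q$, and $T_i\cS_i\cong\cS_i[-1]$. There are triangles
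\begin{gather}
\Hom^*(\cS_i,Y)\otimes\cS_i\to Y\to T_iY,\label{triangle}\\
T_i^{-1}Y\to Y\to\Hom^*(Y,\cS_i)^\vee\otimes\cS_i.\label{cotriangle}
\end{gather}

For $s\in\Gamma$ the objects $\cS_{(s,\lambda)}$ are pairwise orthogonal. Set
\[
\bS_s=\bigoplus_\lambda\cS_{(s,\lambda)},\qquad\bS=\bigoplus_{s\in\Gamma}\bS_s,\qquad T_s=\prod_\lambda T_{(s,\lambda)}.
\]
If $m_{st}=m$ is finite, the subquiver on $\{s,t\}\times\Lambda$ is a disjoint union of diagrams $A_{m-1}$. In the braid group of $A_{m-1}$, both alternating products of length $m$ of the odd and even halves of a Coxeter element equal the half twist \cite{BS}. Hence $\sigma_s\mapsto T_s$ defines an action of $\Br$ on $\cD$, up to isomorphism.

An object is \emph{supported on} $J\subset\widehat\Gamma$ if its cohomology vanishes at all vertices outside $J\times\Lambda$. We use repeatedly that $T_i^{\pm1}$ does not change the cohomology at vertices other than $i$.

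\subsection{Dimension vectors}

\begin{Lemma}\label{fusion}
There are exact endofunctors $-\otimes\lambda$ of $\cD$ which preserve $\cA$, such that $-\otimes\lambda$ is self-adjoint and
\[
\cS_{(s,\mu)}\otimes\lambda\cong\bigoplus_\nu\Hom(\nu,\mu\otimes\lambda)\otimes\cS_{(s,\nu)}.
\]
Moreover $(\beta Y)\otimes\lambda\cong\beta(Y\otimes\lambda)$ for all $\beta\in\Br$ and $Y\in\cD$.
\end{Lemma}
\begin{proof}
For $s<t$, choose bases of $\Hom(V_{st}\otimes\lambda,\mu)$ and $\Hom(V_{st}\otimes\mu,\lambda)$ which are dual under the trace pairing. A representation of the double of $Q$ then becomes a family of (ind-)objects $M_s$ of $\cF$, with maps $x_{st}\colon V_{st}\otimes M_s\to M_t$ for $s\neq t$. By cyclicity of the trace, the preprojective relation at $(s,\lambda)$ is a non-zero multiple of the $\lambda$-component of
\[
\sum_t\pm\,x_{ts}\circ(\mathrm{id}\otimes x_{st})\circ(\mathrm{coev}\otimes\mathrm{id})=0,
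\]
where the sign records whether $t>s$. Tensoring on the right by $\lambda$ preserves this equation. The resulting functor is exact, is self-adjoint since $\lambda$ is self-dual, and acts on simples as stated. It therefore passes to $\cD$.

The object $T_sY$ is the cone of the evaluation map $\bigoplus_\mu\Hom^*(\cS_{(s,\mu)},Y)\otimes\cS_{(s,\mu)}\to Y$. By adjunction, $-\otimes\lambda$ takes this to the evaluation map for $Y\otimes\lambda$. This proves the last claim for $T_s$, hence for its inverse, and hence in general.
\end{proof}

Let $\bR^{\widehat\Gamma}$ have basis $\alpha_s$ and the Tits form $(\alpha_s,\alpha_t)=-2\cos(\pi/m_{st})$, so that $(\alpha_s,\alpha_s)=2$. Define an additive function $\udim$ on $\cD$ by $\udim\cS_{(s,\lambda)}=d(\lambda)\alpha_s$. Checking on simples with \eqref{regular} gives
\begin{equation}\label{euler}
(\udim Y,\udim Z)=\sum_\lambda d(\lambda)\,\chi(Y,Z\otimes\lambda).
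\end{equation}
It follows that $T_s$ acts on dimension vectors by the reflection $s$.

Call $Y$ \emph{balanced} if each $Y\otimes\lambda$ is a summand of a sum of copies of $Y$. The object $\bS$ is balanced, and the property is preserved by $\Br$ and by taking cohomology. If $Y$ is balanced, then by adjunction the vanishing of $\Hom(Y,\cS_{(s,\lambda)}[k])$ does not depend on $\lambda$, and likewise for maps in the other direction.

\subsection{Tilts}
Suppose that $\beta\cA\subset\cD^{[0,1]}$. Then $\beta\cA$ is the tilt of $\cA$ at the torsion pair $(\cA\cap\beta\cA[1],\,\cA\cap\beta\cA)$. Writing $\mathsf{t}$ for the torsion part and $H^k=H^k(Y)$, there are exact sequences
\begin{equation}\label{tilt}
0\to\beta^{-1}(H^k/\mathsf{t}H^k)\to H^k(\beta^{-1}Y)\to\beta^{-1}(\mathsf{t}H^{k+1})[-1]\to0.
\end{equation}

\begin{Lemma}\label{one twist}
Let $(T,\cS)$ be either $(T_i,\cS_i)$ or $(T_s,\bS_s)$.
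\begin{enumerate}
\item $TY\in\cD^{\leq0}$ if and only if $Y\in\cD^{\leq0}$ and $\Hom(Y,\cS)=0$.
\item $T^{-1}$ preserves $\cD^{\leq0}$, and $T$ preserves $\cD^{\geq0}$.
\item $T\cA$ is the tilt of $\cA$ at the torsion class $\operatorname{add}\cS$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Let $h$ be the top degree of $Y$. By \eqref{triangle} and Serre duality, $TY\in\cD^{\leq h+1}$, and $H^{h+1}(TY)\neq0$ exactly when $\Hom(H^h(Y),\cS)\neq0$. If this Hom space vanishes, then $H^h(Y)\notin\operatorname{add}\cS$, so the map $H^h(Y)\to H^h(TY)$ is non-zero. This proves (1), and (2) follows. Thus $T\cA\subset\cD^{[0,1]}$. A torsion module is moved out of degree zero by $T^{-1}$, so it vanishes away from the twisted vertices. Since $T^{-1}\cS\cong\cS[1]$, this gives (3).
\end{proof}

\begin{Lemma}\label{reduced}
For $w\in W$ we have $\sigma_w\cA\subset\cD^{[0,1]}$. If $sw>w$, then $\sigma_w^{-1}\bS_s\in\cA$.
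\end{Lemma}
\begin{proof}
Suppose that the first claim holds for $w$, and that $sw>w$. A simple module is either torsion or torsion-free. Since $w^{-1}\alpha_s$ is a positive root, each $\cS_{(s,\lambda)}$ is torsion-free, which is the second claim. Any $Y\in\sigma_w\cA$ then satisfies $\Hom(Y[1],\bS_s)=0$, so $T_sY\in\cD^{[0,1]}$ by Lemma~\ref{one twist}. This is the first claim for $sw$.
\end{proof}

\subsection{Vanishing}
The next two lemmas are versions of the spectral sequence argument in \cite[\S6]{SW}.

\begin{Lemma}\label{vanishing}
Let $E\in\cD^{\leq0}$, $M=H^0(E)$ and $j\in\{0,1\}$. If $\Hom^*(M,\tau_{<p}Y)=0$ and $\Hom(E,Y[p+j])=0$, then $\Ext^j(M,H^p(Y))=0$.
\end{Lemma}
\begin{proof}
Set $N=H^p(Y)$. For degree reasons, both of the maps
\[
\Hom(M,N[j])\to\Hom(E,N[j])\to\Hom(E,(\tau_{\geq p}Y)[p+j])
\]
are injective. By the first hypothesis, every map $M\to N[j]$ lifts to $(\tau_{\leq p}Y)[p+j]$. So the composite factors through $\Hom(E,Y[p+j])=0$.
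\end{proof}

\begin{Lemma}\label{rigid}
If $Y\in\cD$ is spherical, then $\Ext^1(H^*(Y),H^*(Y))=0$.
\end{Lemma}
\begin{proof}
The spectral sequence
\[
E_2^{p,q}=\bigoplus_k\Ext^p(H^k(Y),H^{k+q}(Y))\Rightarrow\Hom^{p+q}(Y,Y)
\]
is confined to $0\leq p\leq2$, so the column $p=1$ survives. Hence $E_2^{1,q}=0$ unless $q=\pm1$. The space $E_2^{1,-1}$ is a quotient of the space of endomorphisms which vanish on cohomology, so it is zero. Its Serre dual is $E_2^{1,1}$.
\end{proof}

\section{Induction on the top cohomology}

Fix an object $E$ supported on $\Gamma$ and an integer $n$, and set
\[
K^n=K^n(E)=\{\beta\in\Br\mid\beta^{-1}E\in\cD^{\leq n}\}.
\]
For $\beta\in K^n$, write $M(\beta)=H^n(\beta^{-1}E)$ and $x(\beta)=\udim M(\beta)\in\bR^\Gamma_{\geq0}$. A subset of $\Br$ is \emph{connected} if it spans a connected subgraph of the Cayley graph with edges $\{\beta,\beta\sigma_s\}$. The aim of this section is to show that any two elements of $K^n$ are joined by a path in $K^n$.

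\subsection{Local moves}
By Lemma~\ref{one twist}, $K^n$ is closed under right multiplication by $\Br^+$. For $\beta\in K^n$, we have $\beta\sigma_s^{-1}\in K^n$ if and only if $\Hom(M(\beta),\bS_s)=0$. By \eqref{tilt}, $M(\beta\sigma_s)=T_s^{-1}(M(\beta)/\mathsf{t}M(\beta))$. Hence $x=x(\beta)$ and $x'=x(\beta\sigma_s)$ agree away from $s$, and
\begin{equation}\label{edge}
x_s+x'_s\geq\sum_{t\neq s}2\cos(\pi/m_{st})\,x_t.
\end{equation}

\begin{Lemma}\label{rank two}
Suppose that $s\neq t$ and $\beta\sigma_s^{-1},\beta\sigma_t^{-1}\in K^n$. Then the alternating product $\beta\sigma_t^{-1}\sigma_s^{-1}\cdots$ with $l$ inverse letters lies in $K^n$, for every finite $l\leq m_{st}$.
\end{Lemma}
\begin{proof}
Suppose that $\beta\sigma_w^{-1}\in K^n$, where $w\in W_{\{s,t\}}$, and that $rw>w$ with $r\in\{s,t\}$. The condition for $\beta\sigma_w^{-1}\sigma_r^{-1}$ to lie in $K^n$ is $\Hom(\beta^{-1}E[n],\sigma_w^{-1}\bS_r)=0$. By Lemma~\ref{reduced} the target is a module supported on $\{s,t\}$. By hypothesis $M(\beta)$ has no non-zero maps to such a module.
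\end{proof}

The following is of the type proved in \cite{BT,Jen}.

\begin{Lemma}\label{descent}
Let $u$ be a positive word with $u\sigma_s^{-1}\in K^0(\bS)$. Then braid relations transform $u$ into a word ending in $\sigma_s$.
\end{Lemma}
\begin{proof}
Induct on the length of $u$. It is not empty, since $\Hom(\bS,\bS_s)\neq0$. Suppose that it ends in $\sigma_t$ with $t\neq s$. By Lemma~\ref{rank two} and repeated use of the inductive hypothesis, $u$ can be made to end in the alternating word $\cdots\sigma_s\sigma_t$ of any finite length $l\leq m_{st}$. So $m_{st}$ is finite, and one more relation finishes the proof.
\end{proof}

Let $J$ be spherical. The subgroup $\Br_J$ generated by $J$ is the Artin group of $J$ \cite{vdL}. Order a coset $R=\gamma\Br_J$ by declaring $\beta\preceq\beta'$ when $\beta^{-1}\beta'\in\Br_J^+$. By \cite{BS,Del}, any two elements of $R$ have an upper bound and a lower bound. Moreover, for distinct $s,t\in J$, any element below both $\beta\sigma_s^{-1}$ and $\beta\sigma_t^{-1}$ is below $\beta\Delta_{st}^{-1}$, where $\Delta_{st}$ lifts the longest element of $W_{\{s,t\}}$.

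\begin{Lemma}\label{lower bound}
Any two elements of $R\cap K^n$ have a common upper bound and a common lower bound in $R\cap K^n$. In particular they are joined by a path in $R\cap K^n$.
\end{Lemma}
\begin{proof}
Any upper bound lies in $K^n$. Let $\gamma\in R$ be a lower bound. On the set of $\beta\in R\cap K^n$ with $\beta\succeq\gamma$, consider the moves $\beta\to\beta\sigma_s^{-1}$ which stay in the set. They terminate, and by Lemma~\ref{rank two} they are locally confluent. A common upper bound reduces to both of the given elements, so by Newman's lemma these reduce to a common element.
\end{proof}

\subsection{Nef parts}
Call $P\in\bR^\Gamma_{\geq0}$ \emph{nef} if $(P,\alpha_s)\leq0$ for all $s\in\Gamma$. The first part of the next lemma is Zariski decomposition, proved as in \cite{Bau}.

\begin{Lemma}\label{zariski}
Let $x\in\bR^\Gamma_{\geq0}$.
\begin{enumerate}
\item There is a greatest nef vector $P\leq x$. The support $J$ of $x-P$ is spherical, and $(P,\alpha_s)=0$ for $s\in J$.
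\item Let $J$ be spherical, and let $P,P'$ be nef with $(P,\alpha_s)=0$ for $s\in J$. If $P'\leq P$ away from $J$, then $P'\leq P$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(1) The nef vectors below $x$ form a non-empty compact set which is closed under coordinatewise maximum. If $s\in J$ and $(P,\alpha_s)<0$, then $P_s$ could be increased. If $J$ is not spherical, the form on $\bR^J$ is not positive definite. Perron--Frobenius then gives a non-zero nef vector supported on $J$, and a small multiple of it could be added to $P$.

(2) The positive part $y$ of $P'-P$ is supported on $J$. Then $(y,y)\leq(y,P'-P)=(y,P')\leq0$, so $y=0$.
\end{proof}

Write $P(\beta)$ and $J(\beta)$ for the data attached to $x(\beta)$, and call the sum of the coordinates of $P(\beta)$ the \emph{height} of $\beta$. Only finitely many heights lie below any given bound. Indeed, $P(\beta)$ is determined by $J(\beta)$ and by its coordinates away from $J(\beta)$, and these are non-negative integer combinations of the $d(\lambda)$.

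\subsection{Spherical cosets}\label{cosets}
Throughout this subsection, $J$ is spherical, $R$ is a coset of $\Br_J$, and $P$ is a nef vector with $(P,\alpha_s)=0$ for $s\in J$. We assume that $x(\beta)$ agrees with $P$ away from $J$ for one, and hence for every, $\beta\in R\cap K^n$. Set
\[
R^-=\{\beta\in R\cap K^n\mid x(\beta)\not\geq P\}.
\]
By Lemma~\ref{zariski}(2), every $\beta\in R\cap K^n$ has $P(\beta)\leq P$, and $R^-$ is the set where $P(\beta)\neq P$.

For $\beta\in R\cap K^n$ and a linear form $\theta$ on $\bR^J$, define
\[
g_\beta(\theta)=\max_U\ \theta\bigl(\udim M(\beta)/U-P\bigr),
\]
where $U$ runs over the submodules of $M(\beta)$ supported on $J$. This is a convex function of $\theta$. Every $\theta$ can be written as $\theta_0\circ w^{-1}$, with $w\in W_J$ and $\theta_0(\alpha_s)\geq0$ for all $s\in J$. We then say that $\theta$ lies in the chamber of $w$.

\begin{Lemma}\label{apartment}
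With notation as above, $g_\beta(\theta)=\theta_0\bigl(x(\beta\sigma_w)-P\bigr)$.
\end{Lemma}
\begin{proof}
Set $M=M(\beta)$, and consider the torsion pair of $\sigma_w\cA$. Torsion modules are supported on $J$. By \eqref{tilt}, $x(\beta\sigma_w)=w^{-1}\udim(M/\mathsf{t}M)$, and $w$ fixes $P$. The form $\theta$ is non-positive on torsion modules, and non-negative on torsion-free modules supported on $J$. Hence
\[
\theta(\udim U)\geq\theta(\udim(U\cap\mathsf{t}M))\geq\theta(\udim\mathsf{t}M)
\]
for each $U$, and the maximum is attained at $U=\mathsf{t}M$.
\end{proof}

\begin{Proposition}\label{connected}
Any two elements of $R^-$ are joined by a path in $R^-$. If $\gamma\in R\cap K^n$ lies below an element of $R^-$, then $g_\gamma$ takes a negative value.
\end{Proposition}
\begin{proof}
For $\beta\in R\cap K^n$, let $R^-_\beta$ be the set of elements $\beta\sigma_w$, with $w\in W_J$, that lie in $R^-$. By Lemma~\ref{apartment}, these correspond to the chambers which meet the open convex set $\{g_\beta<0\}$. So $R^-_\beta$ is connected or empty.

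We claim that if $s\in J$ and $R^-_{\beta\sigma_s}$ is non-empty, then it meets $R^-_\beta$. Write $g=g_{\beta\sigma_s}$, and suppose that $g(\theta)<0$ and $\theta(\alpha_s)<0$. Any quotient $\bar M$ of $M(\beta\sigma_s)$ satisfies $\Hom(\bar M,\bS_s)=0$. Let $a\alpha_s$ be the dimension vector of its largest submodule supported on $\{s\}$. By \eqref{euler} and Serre duality, $(\udim\bar M,\alpha_s)\leq a$. So, for the quotients appearing in the definition of $g$,
\[
\theta\bigl(s(\udim\bar M-P)\bigr)\leq\theta(\udim\bar M-a\alpha_s-P)\leq g(\theta).
\]
Thus $g(\theta\circ s)<0$. We may therefore choose $\theta$ with $g(\theta)<0$ and $\theta(\alpha_s)>0$. If $\theta$ lies in the chamber of $w$, then $sw>w$, so $\beta\sigma_s\sigma_w=\beta\sigma_{sw}$ lies in both sets. This proves the claim.

Now let $\gamma\preceq\beta$ with $\gamma\in R\cap K^n$ and $\beta\in R^-$. Applying the claim one letter at a time shows that $R^-_\gamma$ is non-empty, and is joined to $\beta$ inside $R^-$. Both statements follow, the first by Lemma~\ref{lower bound}.
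\end{proof}

We also need to know that if the height can be lowered somewhere in $R$, then it can be lowered locally.

\begin{Proposition}\label{local}
Suppose that $R^-\neq\emptyset$, and that $\beta\in R\cap K^n$ has $P(\beta)=P$. Then $R^-$ meets $\beta\Br_{J(\beta)}$.
\end{Proposition}

The proof is postponed to \S\ref{postponed}.

\subsection{Connectedness}

\begin{Theorem}\label{convexity}
For every $n$, any two elements of $K^n$ are joined by a path in $K^n$.
\end{Theorem}
\begin{proof}
Any path in $\Br$ lies in some $K^{n}$. So it suffices to replace a path in $K^n$, with ends in $K^{n-1}$, by a path in $K^{n-1}$ with the same ends. The ends have height zero. Let $h$ be the greatest height on the path.

We first attach a coset to each edge having an end of height $h$. Let the edge have type $s$, and let $x\geq x'$ be the vectors at its ends, which are comparable since they differ only at $s$. Let $P$ be the nef part of $x$, which has height $h$. Let $J$ be the union of $\{s\}$ and the support of $x-P$. We claim that $J$ is spherical and that $(P,\alpha_t)=0$ for $t\in J$. If $x_s>P_s$, this is Lemma~\ref{zariski}. Otherwise \eqref{edge} gives
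\[
2P_s\geq x_s+x'_s\geq\sum_{t\neq s}2\cos(\pi/m_{st})x_t\geq\sum_{t\neq s}2\cos(\pi/m_{st})P_t\geq2P_s.
\]
Equality holds throughout, so $(P,\alpha_s)=0$, and $s$ commutes with every element of the support of $x-P$. This proves the claim. The coset of $\Br_J$ containing the edge is thus as in \S\ref{cosets}.

Suppose that $h>0$. Let $\beta_1,\dots,\beta_r$ be a maximal run of consecutive vertices of height $h$, with neighbours $\beta_0$ and $\beta_{r+1}$. Adjacent vertices have comparable nef parts, so the whole run has the same nef part $P$. Let $R_l$ be the coset attached to the edge $\{\beta_l,\beta_{l+1}\}$. Then
\[
\beta_l\Br_{J(\beta_l)}\subset R_{l-1}\cap R_l\qquad\text{for }1\leq l\leq r.
\]
Now $\beta_0\in R_0^-$. By Proposition~\ref{local} and induction, $R_{l-1}^-$ meets $R_l^-$ for each $l$. Also $\beta_{r+1}\in R_r^-$. By Proposition~\ref{connected}, the run can be bypassed through vertices of height less than $h$. After finitely many such replacements, $h=0$.

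When $h=0$, each $M(\beta)$ on the path is supported on $J(\beta)$. Set $\tilde\beta=\beta\sigma_{w}$, where $w$ is the longest element of $W_{J(\beta)}$. Every module supported on $J(\beta)$ is torsion for $\sigma_w\cA$, since $w^{-1}$ makes its dimension vector non-positive. Hence $\tilde\beta\in K^{n-1}$ by \eqref{tilt}. At the ends of the path $\tilde\beta=\beta$. For each edge $\{\beta,\beta'\}$, both $\tilde\beta$ and $\tilde\beta'$ lie in the attached coset, so they are joined in $K^{n-1}$ by Lemma~\ref{lower bound}.
\end{proof}

\begin{Corollary}\label{positivity}
We have $K^0(\bS)=\Br^+$. Moreover $\beta=1$ if and only if $H^*(\beta^{-1}\cS_i)\cong\cS_i$ for all $i\in I$.
\end{Corollary}
\begin{proof}
The set $K^0(\bS)$ contains $\Br^+$ and is connected. By Lemma~\ref{descent}, no edge inside it leaves $\Br^+$. This proves the first claim.

Suppose that $\beta^{-1}\cS_i\cong\cS_i[k_i]$ for all $i$. Cohomology at the vertices $(o,\lambda)$ is never changed, so $k_{(o,\lambda)}=0$. The space $\Hom^*(\cS_{(o,\lambda)},\cS_{(s,\lambda)})$ is non-zero and lies in a single degree, so $k_{(s,\lambda)}=0$ too. Hence $\beta$ and $\beta^{-1}$ both lie in $\Br^+$. Their exponent sums are then zero, so $\beta=1$.
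\end{proof}

\subsection{Proof of \ref{local}}\label{postponed}
Set $J'=J(\beta)$, and suppose for a contradiction that $R^-$ misses $\beta\Br_{J'}$.

\emph{Step 1: choices.} Replace $\beta$ by an element of $\beta\Br_{J'}\cap K^n$ for which the support of $x-P$ is smallest, and replace $J'$ by this support. Now, for every element of $\beta\Br_{J'}\cap K^n$, the vector $x-P$ is strictly positive on $J'$ and zero elsewhere.

By Lemma~\ref{lower bound}, choose $\gamma\in R\cap K^n$ below both $\beta$ and some element of $R^-$. Replace $\beta$ by a minimal element of $\beta\Br_{J'}$ above $\gamma$, and write $\beta=\gamma u$ with $u\in\Br_J^+$. Set
\[
E'=\beta^{-1}E[n],\qquad M=H^0(E'),\qquad Y=u^{-1}\bS.
\]
Both $E'$ and $Y$ lie in $\cD^{\leq0}$, and $Y$ is balanced. The following hold.
\begin{enumerate}
\item[(a)] $\Hom(Y,Y[k])=0=\Hom(E',Y[k])$ for $k<0$. This is because $uY\in\cA$ and $uE'\in\cD^{\leq0}$.
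\item[(b)] $\Hom(Y,\cS_i)\neq0$ for all $i\in J'\times\Lambda$. Otherwise, since $Y$ is balanced, $u\sigma_s^{-1}\in K^0(\bS)$ for some $s\in J'$. Lemma~\ref{descent} would then contradict the minimality of $\beta$.
\item[(c)] For each non-zero linear form $\theta$ on $\bR^{J'}$, some submodule $U\subset M$ supported on $J'$ has $\theta(\udim M/U-P)>0$. This is Lemma~\ref{apartment} for the coset $\beta\Br_{J'}$.
\end{enumerate}
From now on, $U$ always denotes a submodule of $M$ supported on $J'$.

\emph{Step 2: the lower cohomology of $Y$.} Say that an object $Z$ is \emph{negligible} if $\Hom^*(M,Z)=0$ and $\Hom^*(\cS_i,Z)=0$ for all $i\in J'\times\Lambda$. Suppose that $p<0$ and that $\tau_{<p}Y$ is negligible, as it is for $p\ll0$. Set $N=H^p(Y)$.

First, $\Hom(\cS_i,N)=0$ for $i\in J'\times\Lambda$. A non-zero map would lift to $\cS_i\to Y[p]$. Composing with a map from (b) would give a map $Y\to Y[p]$ which is non-zero on $H^0$, contrary to (a).

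Now let $p\leq-2$. By (a) and Lemma~\ref{vanishing}, $\Hom(M,N)=\Ext^1(M,N)=0$. Since $\Hom(U,N)=0$, the same vanishing holds for each $M/U$. As $N$ is balanced, \eqref{euler} gives
\[
(\udim M/U,\udim N)\geq0,
\]
with equality only if $\Hom^*(M/U,N)=0$. On the other hand $(P,\udim N)\leq0$, because $P$ is nef. By (c), the form $-(\,\cdot\,,\udim N)$ must therefore vanish on $\bR^{J'}$. Hence
\[
(\udim M/U,\udim N)=(P,\udim N)\leq0,
\]
and so $\Hom^*(M/U,N)=0$ for every $U$. It follows that $N$ is orthogonal to $M$, to every $U$, and thus to every composition factor of every $U$. Applying (c) to minus a coordinate function shows that, for each $s\in J'$, some $\cS_{(s,\lambda)}$ is such a factor. Since $N$ is balanced, it is negligible.

By induction $\tau_{\leq-2}Y$ is negligible, and $\Hom(U,H^{-1}(Y))=0$ for all $U$.

\emph{Step 3: the contradiction.} Fix $U$, and form the triangle $F\to E'\to M/U$. Then $F\in\cD^{\leq0}$ and $H^0(F)=U$. Set $Y'=\tau_{\geq-1}Y$. By Step 2, $\Hom(F,Y'[k])=0$ for $k<0$. Hence
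\[
\Hom(M/U,Y'[k])\to\Hom(E',Y'[k])
\]
is injective for $k\leq0$. The same holds with $Y$ in place of $Y'$, since $\Hom^*(M/U,Y)\cong\Hom^*(M/U,Y')$. Together with (a), this gives $\Hom(F,Y[k])=0$ for $k<0$. Equivalently $\Hom(uF,\bS[k])=0$ for $k<0$. As $uF$ is supported on $\Gamma$, it lies in $\cD^{\leq0}$.

It follows that $u(M/U)\in\cD^{\leq0}$. It also lies in $\cD^{\geq0}$ by Lemma~\ref{one twist}(2), so it is a module. It is a quotient of $H^0(uE')=M(\gamma)$, since $H^1(uF)=0$, and the kernel is supported on $J$. Let $\bar u\in W_J$ be the image of $u$. For every linear form $\theta$ on $\bR^J$, we obtain from (c) that
\[
g_\gamma(\theta)\geq\max_U\ \theta\bigl(\bar u(\udim M/U-P)\bigr)\geq0.
\]
This contradicts Proposition~\ref{connected}.\qed

\section{Crystals and the algorithm}

\subsection{Rigid modules}
Let $B=B(\infty)$ be the crystal of the symmetric Cartan matrix $c_{ij}=\chi(\cS_i,\cS_j)$. Write $b_0$ for its highest element, $e_i,f_i,\varepsilon_i$ for its structure maps, and $e_i^*,f_i^*,\varepsilon_i^*$ for their conjugates under Kashiwara's involution, which fixes $b_0$. Set $e_i^{\max}b=e_i^{\varepsilon_i(b)}b$, and similarly with stars. Write $|b|\in\mathbb{N}^I$ for minus the weight of $b$.

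Kashiwara and Saito \cite[\S5]{KS} identify the elements $b\in B$ with the irreducible components of the varieties of nilpotent $\Pi$-modules of dimension $|b|$. Call a module $M$ \emph{generic} if its orbit is dense in a component, and write $b(M)$ for that component. A rigid module has open orbit by Voigt's lemma, so it is generic. For generic $M$, their construction has the following properties.
\begin{itemize}
\item $\varepsilon_i(b(M))=\dim\Hom(M,\cS_i)$. The kernel of the map from $M$ onto its largest quotient in $\operatorname{add}\cS_i$ is generic, and corresponds to $e_i^{\max}b(M)$.
\item $\varepsilon_i^*(b(M))=\dim\Hom(\cS_i,M)$. The quotient of $M$ by its largest submodule in $\operatorname{add}\cS_i$ is generic, and corresponds to $(e_i^*)^{\max}b(M)$.
\end{itemize}
By Lemma~\ref{rigid}, a spherical object $Y$ has well-defined invariants $b(Y)=b(H^*(Y))$ and $b^k(Y)=b(H^k(Y))$.

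\subsection{Twists as crystal operators}
Fix $i\in I$. Given $b\in B$, set $a=\varepsilon_i^*(b)$ and $t=\varepsilon_i((e_i^*)^{\max}b)$. Then $b=(f_i^*)^af_i^{\,t}\,\bar b$, where $\bar b=e_i^{\max}(e_i^*)^{\max}b$. Call this the \emph{first form} of $b$. Exchanging starred and unstarred operators gives the \emph{second form}.

\begin{Proposition}\label{twist formula}
Let $Y$ be spherical. If $b(Y)$ has first form $(f_i^*)^af_i^{\,t}\,\bar b$, then $b(T_i^{-1}Y)$ has second form
\[
f_i^{\,a}(f_i^*)^c\,\bar b,\qquad\text{where}\quad c+t=-\sum_jc_{ij}|\bar b|_j.
\]
The same holds for each $b^k$, except that the exponent $a$ in $b^k(T_i^{-1}Y)$ is $\varepsilon_i^*(b^{k+1}(Y))$.
\end{Proposition}
\begin{proof}
Write $\cS=\cS_i$. Let $M_0$ be the quotient of $H^k(Y)$ by its largest submodule $\cS^{a_k}$ in $\operatorname{add}\cS$. Let $M_1$ be the kernel of the map from $M_0$ onto its largest quotient $\cS^t$ in $\operatorname{add}\cS$. Then $b(M_1)=\bar b$ is the element in the first form of $b^k(Y)$.

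Since $\Hom(\cS,M_0)=0$, we have $\Ext^2(M_0,\cS)=0$. So \eqref{cotriangle} and \eqref{tilt} give exact sequences of modules
\begin{gather*}
0\to\cS^{c}\to T_i^{-1}M_0\to M_1\to0,\\
0\to T_i^{-1}M_0\to H^k(T_i^{-1}Y)\to\cS^{a_{k+1}}\to0,
\end{gather*}
where
\[
c=\dim\Ext^1(M_0,\cS)=t-\chi(M_0,\cS)=-t-\chi(M_1,\cS).
\]
Now $\Hom(T_i^{-1}M_0,\cS)=\Hom(M_0,\cS[-1])=0$, so the second sequence exhibits the largest quotient in $\operatorname{add}\cS$. Also $\Hom(\cS,T_i^{-1}M_0)=\Ext^1(\cS,M_0)$ has dimension $c$, so the first exhibits the largest submodule in $\operatorname{add}\cS$. Since $H^k(T_i^{-1}Y)$ is generic, its second form is as stated. Summing both sequences over $k$, the same argument applies to the total cohomology.
\end{proof}

Read backwards, the proposition computes the effect of $T_i$.

\begin{Example}
Let $1$ and $2$ be joined by one edge, and start from $b(\cS_2)=f_2b_0$. Then $b(T_1^{-1}\cS_2)=f_1^*f_2b_0$ corresponds to the uniserial module $M$ with top $\cS_2$ and socle $\cS_1$. Next, $b(T_1^{-2}\cS_2)=f_1f_1^*f_2b_0$ corresponds to $\cS_1\oplus M$. This is indeed the cohomology of $T_1^{-2}\cS_2$.
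\end{Example}

\subsection{Arithmetic in the crystal}
An \emph{expression of length $r$} for $b$ is an identity $b=f_{i_r}^{a_r}\cdots f_{i_1}^{a_1}b_0$, with the $a_l\geq0$ written in binary. A \emph{starred expression} is the same with $f^*$ in place of $f$. Proposition~\ref{twist formula} mixes the two kinds, so the point is to pass between them without increasing the length.

We use Kashiwara's embedding \cite[Theorem 2.2.1]{Kas}, in the explicit form of \cite[\S2]{NZ}. Fix a sequence $j_1,j_2,\dots$ in which each element of $I$ occurs infinitely often. Define $y_1=\varepsilon_{j_1}^*(b)$, $y_2=\varepsilon_{j_2}^*((e_{j_1}^*)^{\max}b)$, and so on. Almost all $y_k$ vanish, and
\[
b=(f_{j_1}^*)^{y_1}(f_{j_2}^*)^{y_2}\cdots b_0.
\]
Set $z_k=y_k+\sum_{l>k}c_{j_kj_l}y_l$. Then $f_i$ acts by adding one to $y_k$, where $k$ is the first position at which $z_k$ is maximal among the positions with $j_k=i$.

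\begin{Lemma}\label{convert}
Given $i\in I$ and an expression of length $r$ for $b$, one can compute
\begin{enumerate}
\item a starred expression of length $r$ for $b$;
\item $\varepsilon_i^*(b)$, and a starred expression of length $r$ for $(e_i^*)^{\max}b$.
\end{enumerate}
This takes $O(r^2)$ additions, subtractions and comparisons of integers bounded by a constant multiple of $\sum_j|b|_j$. The same holds with starred and unstarred exchanged.
\end{Lemma}
\begin{proof}
We first compute $f_j^a$ in one pass, for any $j\in I$. List the values $z_k$ at the positions with $j_k=j$ as $\zeta_1,\zeta_2,\dots$. Put $\mu_p=\max_{q\leq p}\zeta_q$ and $\mu=\max_q\zeta_q$, with $\mu_0=-\infty$.

Adding one at the $p$th such position raises $\zeta_p$ by one, raises the earlier values by two, and fixes the later ones. So $f_j$ acts at the first maximum $p$ exactly $\mu-\mu_{p-1}$ times. It then moves to the first maximum among the earlier positions, whose differences have not changed. By induction, $f_j^a$ adds
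\[
\min(a,\mu-\mu_{p-1})-\min(a,\mu-\mu_p)
\]
at the $p$th position. Beyond the support of $y$ all the $z_k$ vanish. Hence nothing is added after the first position beyond the support which is labelled $j$. Using running sums for the $z_k$, the cost is linear in the index of that position.

For (1), choose the sequence to begin with $i_1,\dots,i_r$, and apply $f_{i_1}^{a_1},\dots,f_{i_r}^{a_r}$ in turn to $y=0$. By the previous paragraph, after $l$ steps $y$ is supported on the first $l$ positions. The final $y$ is the required starred expression.

For (2), begin the sequence with $i,i_1,\dots,i_r$ instead. The final $y$ is supported on the first $r+1$ positions. Its first entry is $\varepsilon_i^*(b)$, and the remaining entries give $(e_i^*)^{\max}b$. The last statement follows by applying Kashiwara's involution.
\end{proof}

\subsection{The algorithm}
We can now prove Theorem~\ref{main}.

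\begin{Theorem}\label{main text}
Given a word of length $L$ representing $\beta\in\Br$, one can decide whether $\beta=1$ in time $O(L^4)$, and whether $\beta\in\Br^+$ in time $O(L^5)$.
\end{Theorem}
\begin{proof}
Expand $\beta^{-1}$ as a product of $L|\Lambda|$ twists $T_j^{\pm1}$. For each $i\in I$, start from $b(\cS_i)=f_ib_0$ and apply these twists in turn, using Proposition~\ref{twist formula}. Every object that occurs is spherical.

For one twist, a bounded number of applications of Lemma~\ref{convert} gives the first or second form of the current element, together with an expression for $\bar b$ of the same length as before. The vector $|\bar b|$ is read off from the exponents. The two new powers are then prefixed one at a time, converting in between. So the length grows by two at each twist, and is always $O(L)$.

By Proposition~\ref{twist formula}, the total dimension grows by at most a constant factor at each twist, so all integers have $O(L)$ bits. One twist therefore costs $O(L^3)$, and all of the $b(\beta^{-1}\cS_i)$ are found in time $O(L^4)$. By Corollary~\ref{positivity}, $\beta=1$ if and only if $|b(\beta^{-1}\cS_i)|$ is the $i$th basis vector for every $i$.

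For the second problem, keep track of the elements $b^k$ separately. Each twist extends the range of degrees by at most one, so there are $O(L)$ of them, and the cost is $O(L^5)$. By Corollary~\ref{positivity}, $\beta\in\Br^+$ if and only if $b^k(\beta^{-1}\cS_i)=b_0$ for all $k>0$ and all $i\in\Gamma\times\Lambda$.
\end{proof}

\section{A complexity question}

We have not tried to optimise the exponent. The expressions above have length $O(L)$ because $B(\infty)$ has no finite set of coordinates outside finite type. For braid groups, Dynnikov's algorithm uses a fixed number of integers and runs in quadratic time.

Our constants also depend on the Coxeter matrix, since $|\Lambda|$ is the product of the numbers $m-1$ over the distinct finite labels $m\geq3$. Theorem~\ref{main} therefore leaves the following open.

\begin{Question}
Is the word problem in each Artin group solvable in quadratic time? Is it solvable in polynomial time when the Coxeter matrix is part of the input?
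\end{Question}

\begin{thebibliography}{99}
\bibitem{Alt} J.~Altobelli, \emph{The word problem for Artin groups of FC type}, J. Pure Appl. Algebra 129 (1998).
\bibitem{Bau} T.~Bauer, \emph{A simple proof for the existence of Zariski decompositions on surfaces}, J. Algebraic Geom. 18 (2009).
\bibitem{BK} P.~Baumann and J.~Kamnitzer, \emph{Preprojective algebras and MV polytopes}, Represent. Theory 16 (2012).
\bibitem{BCHMR} R.~Blasco-Garc\'ia, M.~Cumplido, D.~Holt, R.~Morris-Wright and S.~Rees, \emph{Rewriting in Artin groups without $A_3$ or $B_3$ subdiagrams}, preprint (2024).
\bibitem{Boyd} R.~Boyd, \emph{An introduction to the geometric and combinatorial group theory of Artin groups}, arXiv:2601.08658.
\bibitem{BT} C.~Brav and H.~Thomas, \emph{Braid groups and Kleinian singularities}, Math. Ann. 351 (2011).
\bibitem{BS} E.~Brieskorn and K.~Saito, \emph{Artin-Gruppen und Coxeter-Gruppen}, Invent. Math. 17 (1972).
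\bibitem{BIRS} A.~Buan, O.~Iyama, I.~Reiten and J.~Scott, \emph{Cluster structures for 2-Calabi--Yau categories and unipotent groups}, Compos. Math. 145 (2009).
\bibitem{Cha} R.~Charney, \emph{Artin groups of finite type are biautomatic}, Math. Ann. 292 (1992).
\bibitem{Che} A.~Chermak, \emph{Locally non-spherical Artin groups}, J. Algebra 200 (1998).
\bibitem{Del} P.~Deligne, \emph{Les immeubles des groupes de tresses g\'en\'eralis\'es}, Invent. Math. 17 (1972).
\bibitem{Dyn} I.~Dynnikov, \emph{On a Yang--Baxter map and the Dehornoy ordering}, Russian Math. Surveys 57 (2002).
\bibitem{EGNO} P.~Etingof, S.~Gelaki, D.~Nikshych and V.~Ostrik, \emph{Tensor categories}, Amer. Math. Soc., 2015.
\bibitem{GP} E.~Godelle and L.~Paris, \emph{Basic questions on Artin--Tits groups}, in Configuration Spaces, Ed. Norm., Pisa, 2012.
\bibitem{HW} W.~Hara and M.~Wemyss, \emph{Spherical and semibrick classifications}, arXiv:2205.11552.
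\bibitem{HL} E.~Heng and A.~Licata, \emph{Stability conditions on Calabi--Yau categories associated to Coxeter groups}, preprint (2024).
\bibitem{HR} D.~Holt and S.~Rees, \emph{Artin groups of large type are shortlex automatic with regular geodesics}, Proc. Lond. Math. Soc. 104 (2012).
\bibitem{Jen} L.~T.~Jensen, \emph{The 2-braid group and Garside normal form}, Math. Z. 286 (2017).
\bibitem{Kas} M.~Kashiwara, \emph{The crystal base and Littelmann's refined Demazure character formula}, Duke Math. J. 71 (1993).
\bibitem{KS} M.~Kashiwara and Y.~Saito, \emph{Geometric construction of crystal bases}, Duke Math. J. 89 (1997).
\bibitem{KhS} M.~Khovanov and P.~Seidel, \emph{Quivers, Floer cohomology, and braid group actions}, J. Amer. Math. Soc. 15 (2002).
\bibitem{vdL} H.~van der Lek, \emph{The homotopy type of complex hyperplane complements}, thesis, Nijmegen, 1983.
\bibitem{MOV} A.~Malkin, V.~Ostrik and M.~Vybornov, \emph{Quiver varieties and Lusztig's algebra}, Adv. Math. 203 (2006).
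\bibitem{MS} J.~McCammond and R.~Sulway, \emph{Artin groups of Euclidean type}, Invent. Math. 210 (2017).
\bibitem{NZ} T.~Nakashima and A.~Zelevinsky, \emph{Polyhedral realizations of crystal bases for quantized Kac--Moody algebras}, Adv. Math. 131 (1997).
\bibitem{OAI} OpenAI, \emph{Harmonic heights and the Artin $K(\pi,1)$ conjecture}, preprint (2026), github.com/openai/math.
\bibitem{Park} E.~Park, \emph{Braid group actions on extended crystals}, preprint (2022).
\bibitem{Sai} Y.~Saito, \emph{PBW basis of quantized universal enveloping algebras}, Publ. Res. Inst. Math. Sci. 30 (1994).
\bibitem{ST} P.~Seidel and R.~Thomas, \emph{Braid group actions on derived categories of coherent sheaves}, Duke Math. J. 108 (2001).
\bibitem{SW} I.~Smith and M.~Wemyss, \emph{Double bubble plumbings and two-curve flops}, arXiv:2010.10114.
\end{thebibliography}

\end{document}
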